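# Livšic theory for affine maps of homogeneous spaces, without accessibility or spectral gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shi proved that measurable solutions of the cohomological equation with $C^\infty$ data are smooth, for diagonalizable translations of semisimple homogeneous spaces with a spectral gap. We treat affine maps of finite-volume quotients of arbitrary connected Lie groups. Under two algebraic conditions, $C^r$ data give $C^{r-\varepsilon}$ solutions for every $r>0$, also for a class of noncommutative cocycles. On compact quotients both conditions are necessary. We also prove that invariant measures are the only obstructions to solving the equation.

## 1. Results

Let $G$ be a connected Lie group, $\Gamma$ a lattice, and $\mu$ the Haar probability measure on $X=G/\Gamma$. An *affine map* is $T(g\Gamma)=a\alpha(g)\Gamma$, where $a\in G$ and $\alpha$ is an automorphism with $\alpha(\Gamma)=\Gamma$. It preserves $\mu$, and
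$$T(gx)=\tau(g)Tx,\qquad \tau(g)=a\alpha(g)a^{-1}.$$
Split $\mathfrak g=\mathfrak g^-\oplus\mathfrak g^0\oplus\mathfrak g^+$ according to the eigenvalues of $\tau$ of modulus $<1$, $=1$ and $>1$. Let $G^-,G^0,G^+$ be the corresponding connected subgroups. The group $H$ generated by $G^-$ and $G^+$ is normal. Our two conditions are:

- **(K)** $H\Gamma$ is dense in $G$.
- **(N)** No eigenvalue of $\tau$ on $\mathfrak g/[\mathfrak g,\mathfrak g]$ is a root of unity.

Accessibility means $H=G$. Condition (N) is vacuous for semisimple $G$. Both conditions hold for ergodic automorphisms of tori and nilmanifolds.

Write $f\in C^r_b$ if the functions $v\mapsto f(e^vx)$, $x\in X$, are uniformly bounded in $C^r$ on the unit ball of $\mathfrak g$. We study the equation
$$\varphi\circ T-\varphi=\psi. \tag{1}$$

### Previous results

- For compact *accessible* systems with suitable bunching, Wilkinson [W] showed that measurable solutions are Hölder if $\psi$ is Hölder, and $C^s$ for $s<k-1$ if $\psi\in C^k$. The results for linear cocycles in [ASV, KaS] also assume accessibility.
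- For ergodic automorphisms of $\mathbb T^n$, Veech [V] obtained $C^{k-n}$ solutions from $C^k$ data when $k>n$. Gorodnik and Spatzier [GoS] treated $C^\infty$ data on nilmanifolds. They remarked that they knew no result on tori for $k<n$.
- Dolgopyat [D] treated $C^\infty$ data for rapidly mixing compact group extensions.
- Shi [Sh, Theorem 1.1] treated $\psi\in C_c^\infty+\mathbb R$ when $G$ is semisimple with finite centre, $T$ is an Ad-diagonalizable translation, and $H$ has a spectral gap on $X$. These hypotheses imply (K) and (N). He deduced that if the variance in the central limit theorem vanishes, then the observable has zero integral for every invariant probability measure [Sh, Theorem 1.6].

### New results

Let $\mathcal G\subset GL_d(\mathbb R)$ be the group of block upper triangular matrices, for some fixed block sizes, with orthogonal diagonal blocks. Compact Lie groups, simply connected nilpotent Lie groups and Euclidean motion groups all embed in such groups. Write $C^{r-}$ for "locally $C^s$ for every $s<r$".

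**Theorem A.** *Assume (K) and (N). Let $r>0$ and let $A:X\to\mathcal G$ be $C^r_b$. Every measurable $\xi:X\to\mathbb R^d$ with $\xi(Tx)=A(x)\xi(x)$ a.e. agrees a.e. with a $C^{r-}$ function.*

Taking $\xi=(\varphi,1)$ shows that **every measurable solution of (1) with $\psi\in C_b^r$ is $C^{r-}$**. Taking the cocycle $Z\mapsto AZB^{-1}$, which has the same block form, gives the same regularity for measurable conjugacies between any two $\mathcal G$-valued $C^r_b$ cocycles.

Put $S_n\psi=\sum_{0\le j<n}\psi\circ T^j$.

**Theorem B.** *Assume (K) and (N). Let $\psi\in C^r_b$ be real, with $r>0$ and $\mu(\psi)=0$. Under $\mu$, $S_n\psi/\sqrt n$ converges in law to a centred Gaussian of variance $\sigma^2=\sum_{n\in\mathbb Z}\mu(\psi\cdot\psi\circ T^n)$. The following are equivalent.*

1. *Equation (1) has a measurable solution.*
2. *Equation (1) has a solution in $L^2\cap C^{r-}$.*
3. *$\nu(\psi)=0$ for every invariant probability measure $\nu$.*
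4. *$\nu(\psi)\le0$ for every compactly supported invariant probability measure $\nu$.*
5. *$\sigma=0$.*

The central limit theorem was known in many cases [BG, GoS]; the point is the equivalence. Applied to $\psi=\int_0^1\phi\circ a_t\,dt$, it gives the converse of [Sh, Theorem 1.6].

Periodic measures are dense among the invariant measures of an ergodic toral automorphism [M]. So Livšic's periodic orbit theorem holds for these maps in every Hölder class.

**Corollary.** *Let $T$ be an ergodic toral automorphism and $r>0$. If $\psi\in C^r$ sums to zero over every periodic orbit, then (1) has a $C^{r-}$ solution.*

**Theorem C.**
*(a) Suppose that (K) fails, or that $X$ is compact and (N) fails. Then for some $\theta>0$ and $\psi\in C_b^\theta$, equation (1) has an $L^1$ solution that is not a.e. equal to a continuous function.*

*(b) For every ergodic nonhyperbolic toral automorphism and every $r>0$, there is $\psi\in C^r$ for which (1) has an $L^2$ solution that is not $C^r$.*

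Thus, on compact $X$, measurable rigidity for all Hölder data holds **if and only if** (K) and (N) hold. For semisimple $G$ and any lattice, it holds if and only if (K) holds. Veech [V] gave an example of loss of regularity at $r=1$.

### Quoted results

**(E1)** Lattices in connected Lie groups are finitely generated [GeS].

**(E2)** (John, Strömberg [St].) Let $f$ be measurable on a Euclidean cube. Suppose each subcube $I$ admits a constant $c_I$ with $|\{x\in I:|f(x)-c_I|>1\}|<|I|/4$. Then $f\in\mathrm{BMO}$.

**(E3)** Let $G_s$ be the adjoint group of the largest semisimple quotient of $\mathfrak g$ without compact factors. The image $\Gamma_s$ of $\Gamma$ is a lattice in $G_s$, and the fibration $X\to G_s/\Gamma_s$ has compact fibres [BQ].

**(E4)** Let $\Gamma'$ be an irreducible lattice in a connected centre-free semisimple group $G'$ without compact factors. Each simple factor of $G'$ has a spectral gap on $G'/\Gamma'$ [KM, KeS].

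The last two are used only to control the cusps in Theorem B.

## 2. Conventions

Passing to the universal cover, we assume that $G$ is simply connected. Then $H$ is closed and $G/H$ is simply connected. Put $D=\dim G$, and let $G^{-0}$ be the connected subgroup with Lie algebra $\mathfrak g^-\oplus\mathfrak g^0$.

All groups carry right-invariant Riemannian metrics. The *size* $|g|$ is the distance to the identity within the group under discussion. For some $\lambda<1$ and all $k\ge0$,
$$\|\tau^{\pm k}|_{\mathfrak g^\mp}\|\le C\lambda^k,\qquad \|\tau^{\pm k}|_{\mathfrak g^0}\|\le C(1+k)^D,\qquad |\det\tau|_{\mathfrak g^0}|=1 .$$

The parameter $\delta>0$ is small. We write $f\lessapprox g$, or $f=\widetilde O(g)$, if $|f|\le Cg\log^C(1/\delta)$. Constants may depend on the compact sets involved, but never on $\delta$.

A *leg* is an element of $G^-\cup G^+$. A *path* of length $\ell$ is a sequence of moves $x_{i+1}=s_ix_i$, $0\le i<\ell$, where each $s_i$ is $T$, $T^{-1}$, or a leg of size at most $1$. The *height* $k_i$ is the total exponent of $T$ in the first $i$ moves. The path is *balanced* if $k_\ell=0$.

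For $v\in\mathfrak g^0$ with $|v|\le C^{-1}\ell^{-D}$, the *displaced path*
$$x_i(v)=e^{\tau^{k_i}v}x_i \tag{2}$$
has the same moves, except that each leg is replaced by a conjugate leg of size at most $2$. If the path is balanced, the displaced path runs from $e^vx_0$ to $e^vx_\ell$.

We assume (K) and (N) in Sections 3–6.

## 3. Short paths

**Proposition 1.** *For each compact $\Omega\subset X$ there is a compact $\Omega'\subset X$ with the following property. For all $x,y\in\Omega$, some balanced path in $\Omega'$ of length $\lessapprox1$ joins $x$ to a point $e^vy$ with $v\in\mathfrak g^0$ and $|v|\le\delta$.*

The proof combines Katznelson's Diophantine argument [Ka] with the Solovay–Kitaev commutator scheme; compare [D].

Let $Q=G/H$, $Q'=[Q,Q]$, and let $\pi:Q\to V=Q/Q'$ be the projection. The image $\Delta$ of $\Gamma$ is dense in $Q$, so $[\Delta,\Delta]$ is dense in $Q'$. On the vector space $V$, $\alpha$ and $\tau$ induce the same map. Its eigenvalues have modulus one and are not roots of unity. The dense subgroup $\Lambda=\pi(\Delta)$ is $\tau$-invariant, and finitely generated by (E1).

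**Lemma 2.** *For $v$ in a bounded subset of $V$ there are $0=v_0,v_1,\dots,v_n\in\Lambda$ with $n\le C\log(1/\delta)$, $|v_j|\le C$ and $|v_n-v|\le C\delta$, such that all $v_{j+1}-\tau v_j$ lie in a fixed finite set.*

*Proof.* Let $E=\Lambda\otimes\mathbb R$, and let $E^+$ be its expanding subspace for $\tau$. The natural equivariant surjection $E\to V$ kills $E^+$. No eigenvalue on $E$ is a root of unity, since otherwise a power of $\tau$ would fix a nonzero element of $\Lambda\subset V$.

The rational functionals vanishing on $E^+$ form an invariant rational space. On it, all eigenvalues are algebraic units whose conjugates have modulus at most one. By Kronecker's theorem this space is zero. Since $E^+$ has a basis with algebraic coordinates, Liouville's inequality gives $\|m|_{E^+}\|\ge C^{-1}|m|^{-C}$ for all nonzero $m$ in the dual lattice.

Take a smooth bump of mean one supported in a $\delta$-ball of $E/\Lambda$. Average it against a smooth compactly supported probability density on $E^+$, dilated by $R$. The Fourier mode $m\neq0$ is multiplied by $O(|m|^C/R)$, so the average is $1+O(\delta^{-C}/R)$. Hence a ball of radius $\delta^{-C'}$ in $E^+$ is $\delta$-dense in $E/\Lambda$.

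Lift $v$ to a bounded $\tilde v\in E$. For some $1\le n\le C\log(1/\delta)$ we obtain $w\in E^+$ and $v_n\in\Lambda$ with $|w|\le1$ and $|\tau^nw+\tilde v-v_n|_E\le\delta$. For $0<j<n$, let $v_j$ be a lattice point nearest to $\tau^jw$. All $v_j-\tau^jw$ are bounded in $E$, so the $v_{j+1}-\tau v_j$ lie in a finite set. Projecting to $V$ gives the other assertions. ∎

*Proof of Proposition 1.* The map $g\mapsto a\alpha(g)$ induces a map $T$ of $Q$. Consider words whose letters are $T^{\pm1}$ and right multiplications by elements of a finite symmetric subset of $\Delta$. We shall enlarge this subset finitely many times, independently of $\delta$.

A balanced word acts on $Q$ as right multiplication by an element of $\Delta$. The trajectories of two points $p,p'$ under a word of length $\ell$ stay within $C\ell^D\operatorname{dist}(p,p')$ of each other.

Let $q$ range over a compact subset of $Q$, and let $g$ range over a fixed ball of radius at least $1$ about the identity. Fix a small $\delta_0$ and put $\delta_{k+1}=\delta_k^{5/4}$. We prove the following by strong induction.

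$(*_k)$ *Some balanced word of length at most $\ell_k$ takes $gq$ to within $\delta_k$ of $q$, with trajectory in the ball of radius $R_k$.*

**Step 1: the abelian part.** Apply Lemma 2 to $v=-\pi(g)$ with $\delta=\delta_k^2$. Put $p_n=gq$ and $p_j=T^{-1}(p_{j+1})t_j$. By density and compactness, we can choose the $t_j$ from a finite subset of $\Delta$ so that all $p_j$ lie in a fixed ball.

Choose a fixed bounded open set $O\subset Q$ containing this ball, such that $\pi(O)$ contains a closed ball holding all $\pi(p_j)+v_j$. Starting from $p_0'=p_0$, we construct $p'_j\in O$ with $\pi(p'_j)=\pi(p_j)+v_j$. The discrepancy
$$\pi(p_{j+1})+v_{j+1}-\pi(Tp'_j)=v_{j+1}-\tau v_j-\tau\pi(t_j)$$
lies in a finite subset of $\Lambda$, so one letter corrects it. A further letter, from a finite subset of $[\Delta,\Delta]$, returns the point to $O$.

The resulting word is balanced, has length $O(\log(1/\delta_k))$, and has trajectory in a fixed compact set. It ends at $e^wbq$, where $|w|\le C\delta_k^2$ and $b\in Q'$ is bounded. One more letter from a finite subset of $[\Delta,\Delta]$ replaces $b$ by $b_0\in Q'$ with $|b_0|\le\delta_0/2$.

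**Step 2: commutators.** Suppose $j<k$ and we have reached $e^wb_jq$, with $b_j\in Q'$ and $|b_j|\le\delta_j/2$. Write
$$-\log b_j=\sum_{i\le D}[Y_i,Z_i],\qquad |Y_i|,|Z_i|\le C\delta_j^{1/2}.$$
Applying $(*_j)$ with $g=e^{-Y_i}$ gives a word that acts by $hq\mapsto hcq$, where $c=\exp(Y_i+O(\delta_j))$. Do the same for $Z_i$, and apply the product of the commutators of these words. This replaces $b_j$ by $b_{j+1}\in Q'$ with
$$|b_{j+1}|\le C\delta_j^{3/2}\le\delta_{j+1}/2,$$
provided $\delta_0$ is small. Each constituent word, or its inverse, is applied within $O(\delta_j^{1/2})$ of $q$. So its trajectory lies in the ball of radius $R_j+C\ell_j^D\delta_j^{1/2}$.

After $k$ corrections we obtain $(*_k)$, with
$$\ell_k\le C(5/4)^k+4D\sum_{j<k}\ell_j,\qquad R_k\le\max\Big(C,\ \max_{j<k}\big(R_j+C\ell_j^D\delta_j^{1/2}\big)\Big).$$
Thus $\ell_k$ grows at most exponentially in $k$, hence polynomially in $\log(1/\delta_k)$. The $R_k$ are bounded because $\sum\ell_j^D\delta_j^{1/2}<\infty$.

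**Step 3: lifting.** Choose representatives $g_x,g_y$ of $x,y$ in a compact subset of $G$, and join their images in $Q$ as above, with accuracy $\delta/C$. Lift the trajectory to a fixed compact subset of $G$, starting at $g_x$. Since $\mathfrak g^0$ surjects onto the Lie algebra of $Q$, the last lift can be taken to be $e^vg_y$ with $v\in\mathfrak g^0$, $|v|\le\delta$.

In $X$, successive points differ by $h$ or $hT^{\pm1}$, with $h$ in a fixed compact subset of $H$. By Baire's theorem, such $h$ are products of boundedly many legs of size at most $1$. ∎

## 4. Proof of Theorem A

Put $\theta=\min(r,1)$. We use induction on the number of blocks. Write $\xi=(\xi_1,\xi')$, where $\xi_1$ is the first block. The possibly empty part $\xi'$ is invariant under a cocycle with fewer blocks, so we may assume that it is locally Hölder. Elements of $\mathcal G$ act isometrically on vectors of the form $(\xi_1,0)$.

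### 4.1 Holonomies

A product of $n$ elements from a bounded subset of $\mathcal G$ has norm $O(n^d)$, as one sees by splitting each factor into its block diagonal and nilpotent parts. The Leibniz rule therefore gives:

**(L)** A product of $\widetilde O(1)$ functions with values in a fixed bounded subset of $\mathcal G$, each of $C^r$ norm $\lessapprox1$, has $C^r$ norm $\lessapprox1$.

Let $A_n$, $n\in\mathbb Z$, be the cocycle generated by $A$. For $u\in G^\mp$ put $\mathcal H_N(u,x)=A_{\pm N}(ux)^{-1}A_{\pm N}(x)$. Consecutive terms differ by $O((N+1)^{2d}\lambda^{\theta N}|u|^\theta)$. So $\mathcal H_N$ converges exponentially fast to a continuous function $\mathcal H(u,x)=I+O(|u|^\theta)$ with values in $\mathcal G$.

For $u\in G^-$ we have, almost everywhere,
$$\xi(ux)-\mathcal H_N(u,x)\xi(x)=A_N(ux)^{-1}\,(\xi\circ\tau^N(u)-\xi)(T^Nx).$$
Both $\xi_1\circ\tau^N(u)-\xi_1$ and $N^d(\xi'\circ\tau^N(u)-\xi')$ tend to zero in measure, the latter because $\xi'$ is locally Hölder. So the right side tends to zero in measure. The case $u\in G^+$ is symmetric. Hence, for each leg $u$ and almost every $x$,
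$$\xi(ux)=\mathcal H(u,x)\xi(x),\qquad \xi(Tx)=A(x)\xi(x). \tag{3}$$

As in [ASV, Sh], redefine $\xi$ as its approximate limit on the conull set $X_0$ where that limit exists. Diffeomorphisms preserve density points. So $X_0$ is invariant under $T^{\pm1}$ and $H$, and (3) holds everywhere on $X_0$.

For small $z\in\mathfrak g$, put $g(z)=e^{z^-}e^{z^+}e^{z^0}$. Fubini's theorem in these coordinates shows that, for *every* $y$, we have $e^vy\in X_0$ for almost every small $v\in\mathfrak g^0$.

Now take a balanced path of length $\lessapprox1$ from $x$ to $y'$. We claim that there is a $\mathcal G$-valued function $F$ on $\{v\in\mathfrak g^0:|v|\le\delta^{1/5}\}$ such that
$$\|F\|_{C^r}\lessapprox1,\qquad \xi(e^vy')=\big(F(v)+O(\delta^r)\big)\xi(e^vx)\quad\text{whenever }e^vx\in X_0. \tag{4}$$
Indeed, apply (3) along the displaced path (2), and replace each $\mathcal H$ by $\mathcal H_N$ with $N=\lceil C\log(1/\delta)\rceil$. For large $C$ the total error is $O(\delta^r)$. The result is a product of $\widetilde O(1)$ factors $A(e^{\tau^jv}p)^{\pm1}$ with $|j|\lessapprox1$, so (L) applies. Formula (4) is an approximate form of the self-similarity used in [W].

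### 4.2 Local integrability

Fix $x\in X_0$. By (3), $v\mapsto\xi(e^vx)$ is approximately continuous at $0\in\mathfrak g^0$.

Consider a coordinate cube in $X$ with centre $y$ and side $\delta/C$. Proposition 1 gives a path from $x$ to a point $y'$ within $\delta^2$ of $y$. The cube lies in $\{g(z)y':|z|\le\delta\}$ and has comparable volume. By (3) and (4),
$$\xi(g(z)y')=\big(F(0)+\widetilde O(\delta^\theta)\big)\xi(e^{z^0}x).$$
Outside a set of relative measure $o(1)$, the first block of $\xi(e^{z^0}x)-\xi(x)$ is $o(1)$, and the other blocks are bounded by a positive power of $\delta$. Since $F(0)$ is isometric on the first block and has norm $\lessapprox1$, we get $\xi(g(z)y')=F(0)\xi(x)+o(1)$ outside that set.

This is locally uniform in $y$, so (E2) shows that $\xi$ is locally in BMO. In particular, averages of $|\xi|$ on balls of radius $t$ are $O(\log(1/t))$. Using (3) again, for small $t$ and uniformly for $y$ in compact sets,
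$$t^{-\dim\mathfrak g^0}\int_{v\in\mathfrak g^0,\ |v|\le t}|\xi(e^vy)|\,dv\le C\log(1/t). \tag{5}$$

### 4.3 Oscillation in the central direction

If $\mathfrak g^0=0$, skip this subsection. Fix $0<\varepsilon<\theta/4$ and put $\rho=\delta^{1-\varepsilon}$. For a complex-valued $\kappa\in C_c^\infty(\mathfrak g^0)$ and a nonzero $\omega\in(\mathfrak g^0)^*$, define
$$W_{\kappa,\omega}(y)=\int_{\mathfrak g^0}\kappa(v)\,e^{-i\omega(\rho v)/\delta}\,\xi(e^{\rho v}y)\,dv .$$
Let $(P_s)$ be the assertion that $|W_{\kappa,\omega}(y)|\lessapprox\delta^s$, uniformly for $y$ in compact sets, $\kappa$ in bounded subsets of $C_c^\infty$, and $\omega$ in compact sets not containing $0$. By (5), $(P_0)$ holds.

**Lemma 3.** *Assume $(P_s)$, with $s\geq0$ and $s+\varepsilon\le(1-\varepsilon)r$. The following identities hold up to errors $\widetilde O(\delta^{s+\varepsilon})$, with the same uniformity.*

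*(a) $W_{\kappa,\omega}(e^{\delta w}y)=e^{i\omega(w)}W_{\kappa,\omega}(y)$ for bounded $w\in\mathfrak g^0$.*

*(b) $W_{\kappa,\omega}(cy)=F_{y,x}W_{\kappa,\omega}(cx)$ for all $c\in G^0$ with $|c|\le\delta^{1/4}$. Here $F_{y,x}$ is a $d\times d$ matrix of norm $\lessapprox1$, independent of $c,\kappa,\omega$.*

*(c) $W_{\kappa,\omega}(uy)=\mathcal H(u,y)W_{\kappa,\omega}(y)$ for legs of size at most $1$, and $W_{\kappa,\omega}(Ty)=A(y)W_{\kappa\circ\tau,\omega\circ\tau}(y)$.*

*Proof.* (a) Substitute $e^{\rho v}e^{\delta w}=e^{\rho v'}$. The Baker–Campbell–Hausdorff formula gives $v=v'-\delta^\varepsilon w+\delta E(v')$, with $E$ bounded in $C^\infty$ on bounded sets. The left side becomes $e^{i\omega(w)}W_{\kappa+\delta^\varepsilon\kappa',\omega}(y)$, with $\kappa'$ bounded in $C_c^\infty$. Apply $(P_s)$ to $\kappa'$.

(b) Take a path from $x$ to $y'=e^{v_0}y$, with $v_0\in\mathfrak g^0$ and $|v_0|\le\delta^2$. By (a), we may replace $y$ by $y'$. Insert (4), and expand $F(\log(e^{\rho v}c))$ in $\rho v$ by Taylor's formula.

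- The constant term is $F(0)+\widetilde O(\delta^{\theta/4})$. We set $F_{y,x}=F(0)$.
- The nonconstant terms contribute $\widetilde O(\rho\delta^s)$, by $(P_s)$ applied to $\kappa$ times monomials.
- The remainder and the error in (4) contribute $\widetilde O(\rho^r)$, by (5).

All the errors are $\widetilde O(\delta^{s+\varepsilon})$.

(c) This is the same computation for a single move. For the move $T$, first replace the variable $v$ by $\tau v$. ∎

**Lemma 4.** *Under the hypotheses of Lemma 3, $(P_{s+\varepsilon/2})$ holds.*

*Proof.* Suppose not. Then along a sequence $\delta\to0$ there are bounded $x,\kappa$ and covectors $\omega\to\omega_*\ne0$ such that
$$m:=|W_{\kappa,\omega}(x)|\ge\delta^{s+\varepsilon/2}.$$
Extend $\omega_*$ by zero on $\mathfrak g^\pm$. We show that it kills $[\mathfrak g,\mathfrak g]$ and is fixed by a power of $\tau$, contradicting (N).

Put $U(c)=W_{\kappa,\omega}(cx)$ and $F_c=F_{cx,x}$ for $c\in G^0$. Write $\approx$ for equality up to $O(\delta^\gamma m)$, for some fixed $\gamma>0$. This relation survives multiplication by matrices of norm $\lessapprox1$. By Lemma 3(b),
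$$U(cc')\approx F_{c'}U(c)\qquad(|c|\le\delta^{1/4},\ |c'|\le1). \tag{6}$$
In particular $|U(c')|\lessapprox m$. By Lemma 3(a),
$$w\to w_*\ \text{ and }\ U(e^{\delta w})=U(1)+o(m)\quad\Longrightarrow\quad\omega_*(w_*)\in2\pi\mathbb Z. \tag{7}$$

**$\omega_*$ kills $[\mathfrak g^+,\mathfrak g^-]$.** Let $Z^\pm\in\mathfrak g^\pm$. The commutator of $e^{\sqrt\delta Z^+}$ and $e^{\sqrt\delta Z^-}$ is $g(z)$ with $z=\delta[Z^+,Z^-]+o(\delta)$. So $e^{z^0}$ is a product of six legs of size $o(1)$. Lemma 3(c) gives $U(e^{z^0})=U(1)+o(m)$. By (7), $\omega_*([Z^+,Z^-])\in2\pi\mathbb Z$. Scaling $Z^+$ shows that this value is zero.

**$\omega_*$ kills $[\mathfrak g^0,\mathfrak g^0]$.** Let $Y,Z\in\mathfrak g^0$. Consider the matrices $F_{\exp(j\sqrt\delta Z)}$ for integers $0\le j\le\delta^{-1/10}$. By the pigeonhole principle, two of them differ by $\widetilde O(\delta^{1/(10d^2)})$. By (6), there is therefore $b=e^{tZ}$ with $\delta^{1/2}\le t\le\delta^{2/5}$ such that $U(cb)\approx U(c)$ for all $|c|\le\delta^{1/3}$. Taking $c=e^{(\delta/t)Y}$, we obtain
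$$U(cbc^{-1}b^{-1})\approx U(cbc^{-1})\approx F_{c^{-1}}U(cb)\approx F_{c^{-1}}U(c)\approx U(1).$$
The commutator equals $\exp(\delta[Y,Z]+o(\delta))$. So (7) and scaling give $\omega_*([Y,Z])=0$.

All other brackets of the three summands lie in $\mathfrak g^-\oplus\mathfrak g^+$. Hence $\omega_*$ kills $[\mathfrak g,\mathfrak g]$.

**$\omega_*$ is periodic.** Put $W_k=W_{\kappa\circ\tau^k,\omega\circ\tau^k}$ for $0\le k\le d$. Lemma 3(c) gives $m\le C|W_k(T^{-k}x)|$, and then Lemma 3(b) gives $m\lessapprox|W_k(x)|$.

Fix $w\in\mathfrak g^0$ and put $F=F_{\exp(\delta w)}$. By parts (a) and (b),
$$FW_k(x)\approx e^{i\omega(\tau^kw)}W_k(x).$$
So $F-e^{i\omega(\tau^kw)}I$ has one singular value bounded by a positive power of $\delta$, and all its singular values are $\lessapprox1$. Its determinant therefore tends to zero.

Each of the $d+1$ numbers $e^{i\omega(\tau^kw)}$ is thus within $o(1)$ of one of the $d$ eigenvalues of $F$. It follows that $\omega_*(\tau^jw-\tau^kw)\in2\pi\mathbb Z$ for some $j<k$. This holds for every $w$, and countably many affine hyperplanes cannot cover $\mathfrak g^0$. Hence $\omega_*\circ\tau^j=\omega_*\circ\tau^k$ for some $j<k$. ∎

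Iterating Lemma 4 gives $(P_s)$ for $s=(1-\varepsilon)r-\varepsilon$.

### 4.4 Conclusion

For $*\in\{-,+,0\}$, let $J^*$ be a Schwartz function on $\mathfrak g^*$ whose Fourier transform has compact support and equals $1$ near $0$. Let $\chi^*$ be a smooth cutoff with small support, equal to $1$ near $0$. Put
$$k^*_\delta(w)=\chi^*(w)\,\delta^{-\dim\mathfrak g^*}J^*(w/\delta),\qquad \xi_\delta(y)=\int k^-_\delta(z^-)k^+_\delta(z^+)k^0_\delta(z^0)\,\xi(g(z)y)\,dz .$$
Then $\xi_\delta\to\xi$ in $L^1_{\rm loc}$, and $\|\xi_\delta\|_{C^k}\le C_k\delta^{-k-D}$ on compact sets. Up to errors smaller than every power of $\delta$, each $k_\delta^*$ has integral one and vanishing higher moments.

By truncation and (L), the function $w\mapsto\mathcal H(e^w,x)$ on a small ball of $\mathfrak g^\pm$ is within $O(\delta^r)$ of a function of $C^r$ norm $\lessapprox1$. Therefore $\int k_\delta^\pm(w)\mathcal H(e^w,x)\,dw=I+\widetilde O(\delta^r)$, uniformly in $x$. Integrating first in $z^-$ and then in $z^+$, and using (3) and (5), we get
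$$\xi_\delta(y)=\int k^0_\delta(v)\,\xi(e^vy)\,dv+\widetilde O(\delta^r).$$

For some smooth $\zeta$ with compact support away from $0$,
$$k^0_{\delta/2}(v)-k^0_\delta(v)=\chi^0(v)\,\delta^{-\dim\mathfrak g^0}\int\zeta(\omega)e^{-i\omega(v)/\delta}\,d\omega .$$
Replacing $\chi^0(v)$ by $\chi^0(v/\rho)$ changes this by less than every power of $\delta$. Hence
$$\xi_{\delta/2}-\xi_\delta=\delta^{-\varepsilon\dim\mathfrak g^0}\int\zeta(\omega)W_{\chi^0,\omega}\,d\omega+\widetilde O(\delta^r)=\widetilde O\big(\delta^{\,r-\varepsilon(r+1+D)}\big),$$
where the integral term is absent if $\mathfrak g^0=0$.

Since $\varepsilon$ is arbitrary, the difference is $O(\delta^t)$ on compact sets for every $t<r$. For $s<t$, interpolation with the $C^k$ bound gives, locally,
$$\|\xi_{\delta/2}-\xi_\delta\|_{C^s}\le C\delta^{\,t-s-s(t+D)/k}.$$
The exponent is positive for large $k$. Summing over dyadic $\delta$ proves Theorem A. ∎

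## 5. Mixing

In this section $\|\cdot\|$ is the $L^2(\mu)$ norm, functions are real, and $L^2_0$ is the mean-zero subspace.

**Lemma 5.** *There is an integer $m\lessapprox1$ such that $\|f\|\lessapprox\eta(f)$ for all $f\in L_0^2$, where*
$$\eta(f)=\sup\{\|f\circ T^k\circ b-f\circ T^k\|:\ |k|\le m,\ b\in G,\ |b|\le\delta\}.$$

*Proof.* We may assume $\|f\|=1$ and $\eta=\eta(f)\le1/2$. Convolution with a smooth bump at scale $\delta$ changes $f$ by at most $\eta$ in norm, and at most triples $\eta$. So we may assume instead that $\frac12\le\|f\|\le1$, and that $f$ has Lipschitz constant $O(\delta^{-D-1})$ on compact sets.

Choose a compact $\Omega$ of measure greater than $0.99$ that is the preimage of a subset of $G_s/\Gamma_s$. Let $\Omega_1$ be its closed $1$-neighbourhood. Apply Proposition 1 to $\Omega_1$ with accuracy $\delta^{D+2}$, obtaining $\Omega'$ and a length bound $\ell\lessapprox1$. Take $m=\ell+\lceil C\log(1/\delta)\rceil$.

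A leg of size at most $1$ is conjugated to size at most $\delta$ by some $T^N$ with $|N|\le C\log(1/\delta)$. Consequently the functions $f_k=f\circ T^{-k}$, $|k|\le\ell$, satisfy
$$\|f_k\circ h-f_k\|\le C\eta\quad\text{for $h$ in any fixed compact subset of }H. \tag{8}$$

**The compact part.** Let $\bar f_k(x)$ be the average of $f_k(hx)$ over the unit ball of $H$, with respect to right Haar measure. For a sufficiently large fixed ball $B\subset H$, put
$$O_k(x)^2=\iint_{B\times B}|f_k(hx)-f_k(h'x)|^2\,dh\,dh'.$$
Let $u$ be a leg of size at most $2$. Each of $\bar f_k(x)$, $\bar f_k(ux)$ and $\bar f_{k\pm1}(T^{\pm1}x)$ is an average of $h\mapsto f_k(hx)$ against a bounded probability density on $B$. So these numbers differ by at most $C\,O_k(x)$.

For a small constant $t_0$, the map $(h,v)\mapsto he^v$ is a submersion on $H\times\{v\in\mathfrak g^0:|v|\le t_0\}$. Thus $(h,v)\mapsto he^vy$, restricted to $h\in B$, pushes $dh\,dv$ to a measure at most $C\mu$, uniformly for $y\in\Omega'$. Substituting $h'=h''h$ and using (8) gives
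$$\int_{|v|\le t_0}O_k(e^vy)^2\,dv\le C\eta^2\qquad(y\in\Omega').$$

Let $x,y\in\Omega_1$. Sum these estimates along the displaced paths (2), recalling that $\tau$ preserves $dv$. With $t=C^{-1}\ell^{-D}$ we get
$$\Big(\int_{|v|\le t}|\bar f_0(e^vx)-\bar f_0(e^vy)|^2dv\Big)^{1/2}\le C(\ell\eta+\delta).$$
The term $\delta$ comes from the endpoint error and the Lipschitz bound. Square, integrate over $x,y\in\Omega_1$, and use $e^v\Omega_1\supset\Omega$ and $\|\bar f_0-f\|\le C\eta$. If $f_\Omega$ is the mean of $f$ on $\Omega$, this gives
$$\|f-f_\Omega\|_{L^2(\Omega)}\lessapprox\eta+\delta .$$
Since $f$ has mean zero, $|f_\Omega|\le\|f\|/9$.

**The cusps.** A finite cover of $G_s/\Gamma_s$ is a product of irreducible quotients. The image of $H$ in $G_s$ is connected and normal, and by (K) it contains a simple factor from each of these. By (E4), $H$ has a spectral gap on the product, and hence on $G_s/\Gamma_s$.

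Let $\hat f$ be the square root of the conditional expectation of $f^2$ on $G_s/\Gamma_s$. Then $\|\hat f\circ h-\hat f\|\le\|f\circ h-f\|$, so (8) gives $\|\hat f-\int\hat f\|\le C\eta$. It follows that
$$\|f\|_{L^2(X\setminus\Omega)}\le C\eta+\|f\|/10 .$$
Together, the estimates give $1\lessapprox\eta+\delta$, and hence $1\lessapprox\eta$. ∎

**Proposition 6.** *There is $\beta>0$ such that, for large $n$, $\varepsilon_n=e^{-n^\beta}$ and all $f,g\in L^2$,*
$$|\operatorname{Cov}(f\circ T^n,g)|\le\varepsilon_n\|f\|\|g\|+\|g\|\sup_p\|f\circ p-f\|+\|f\|\sup_u\|g\circ u-g\|,$$
*where $p\in G^{-0}$ and $u\in G^+$ range over elements of size at most $\varepsilon_n$.*

*Proof.* We add small noise to $T$, prove mixing for the noisy system, and then remove the noise.

Let $b,b'$ be independent and Haar-uniform on the $2\delta$-ball of $G$. Put $Mf=\mathbb E(f\circ b)$ and $Pf=M(f\circ T)$. Then
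$$\|f\|^2-\|Mf\|^2=\tfrac12\mathbb E\|f\circ b-f\circ b'\|^2 .$$
For $|b_0|\le\delta$ we have $\|f\circ b_0-f\|\le\|f\circ b_0b-f\circ b'\|+\|f\circ b'-f\circ b\|$. Averaging over $b'$ and over $|b|\le\delta$ gives
$$\|f\circ b_0-f\|^2\le C(\|f\|^2-\|Mf\|^2). \tag{9}$$

Let $f\in L^2_0$, and put $s^2=\|f\|^2-\|P^{2m+1}f\|^2$. At each of the $2m+1$ steps, the loss of squared norm is at most $s^2$. By (9), for $0\le j\le 2m$ the function $(P^jf)\circ T$ moves by at most $Cs$ under the $2\delta$-ball. So it is within $Cs$ of $P^{j+1}f$. Inductively, $\|P^jf-f\circ T^j\|\le Cjs$, and hence $\eta(f\circ T^{m+1})\le Cms$.

Lemma 5 now gives $\|f\|\lessapprox s$. Therefore, for some $C_0$,
$$\|P^n\|_{L^2_0\to L^2_0}\le2\exp\big(-n/\log^{C_0}(1/\delta)\big).$$
Take $\beta<1/(C_0+1)$ and $\delta=\varepsilon_n^2$. The last bound is at most $\varepsilon_n$ for large $n$.

We have $P^nf=\mathbb E(f\circ Tb_n\cdots Tb_1)$, with independent copies $b_j$ of $b$. We claim that for $j\le n$,
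$$Tb_j\cdots Tb_1=p_jT^ju_j,\qquad p_j\in G^{-0},\quad u_j\in G^+,\quad |p_j|,|u_j|\le Cn^{D+1}\delta .$$
Indeed, as long as $|p_j|\le1$ we can write $b_{j+1}p_j=p_jp'u'$, with $p'\in G^{-0}$ and $u'\in G^+$ of size $O(\delta)$. Set $p_{j+1}=\tau(p_jp')$ and $u_{j+1}=\tau^{-j}(u')u_j$. Then $p_{j+1}$ is a product of at most $n$ elements of size $O(n^D\delta)$, and $|u_{j+1}|=O(\delta)$. This proves the claim.

Thus $\langle P^nf,g\rangle=\mathbb E\langle f\circ p_n\circ T^n,\ g\circ u_n^{-1}\rangle$, and the proposition follows. ∎

## 6. Proof of Theorem B

Put $\theta=\min(r,1)$. By Proposition 6, $\sum_{n\ge1}n|\mu(\psi\cdot\psi\circ T^n)|<\infty$. Hence
$$\|S_n\psi\|^2=n\sigma^2+O(1). \tag{10}$$

**The central limit theorem.** We use cumulants, as in [BG]. Let $n_1\le\dots\le n_k$ have largest gap $n=n_{j+1}-n_j$. Products of the $\psi\circ T^{n_i-n_j}$ with $i\le j$ are uniformly $\theta$-Hölder along $G^+$. Products of the $\psi\circ T^{n_i-n_{j+1}}$ with $i>j$ are $\theta$-Hölder along $G^{-0}$, with constant $O_k((1+n)^D)$.

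By Proposition 6, all joint moments factor across the gap, up to $O_k((1+n)^D\varepsilon_n^\theta)$. The joint cumulant vanishes for two independent groups of variables, so it obeys the same bound. Summing over tuples shows that the $k$-th cumulant of $S_N\psi$ is $O_k(N)$. Together with (10), this proves the central limit theorem.

**5 ⇒ 2.** By (10), the functions $\varphi_N=-\frac1N\sum_{n=1}^NS_n\psi$ are bounded in $L^2$. They satisfy $\varphi_N\circ T-\varphi_N=\psi-\frac1N(S_N\psi)\circ T$. A weak limit point solves (1), and Theorem A applies to it.

**2 ⇒ 1** and **3 ⇒ 4** are trivial.

**1 ⇒ 3.** By Theorem A, (1) holds everywhere with a continuous $\varphi$. For any invariant probability measure $\nu$, the uniformly bounded functions $S_n\psi/n=(\varphi\circ T^n-\varphi)/n$ tend to zero in $\nu$-measure. So $\nu(\psi)=0$.

**4 ⇒ 5.** Suppose $\sigma>0$. Choose a compact $\Omega$ with $\mu(\Omega)>0.99$, and let $\Omega_1$ be its closed $1$-neighbourhood. For large $n$, the central limit theorem gives $y\in\Omega\cap T^{-n}\Omega$ with $S_n\psi(y)\ge\sigma\sqrt n$. We construct a bounded orbit that repeatedly follows this orbit segment.

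Put $m=\lceil n^{1/4}\rceil$, $N=m+n$ and $\rho=n^{-2D-2/\theta}$. Let $x\in\Omega_1$. Apply Proposition 6 at time $m$ to Lipschitz bumps on the $\rho$-balls about $x$ and $y$. The product of their integrals is at least $C^{-1}\rho^{2D}$, and the error is $O(\varepsilon_m/\rho)$. So for large $n$, uniformly in $x$, we have $T^mb'x=by$ for some $b,b'$ of size at most $\rho$.

Write $b'=p'u'$ and $\tau^m(p')^{-1}b=u''p$, with $p,p'\in G^{-0}$ and $u',u''\in G^+$. Then $u=\tau^{-m}(u'')^{-1}u'$ has size at most $1$, and $T^mux=py$ with $|p|\le Cn^D\rho$. The orbits of $py$ and $y$ stay within $Cn^{-2/\theta}$ of each other for $n$ steps. Hence
$$T^Nux\in\Omega_1,\qquad S_N\psi(ux)\ge\sigma\sqrt n-Cm .$$

Iterating gives points $x_{k+1}=T^Nu_kx_k$ in $\Omega_1$, with these estimates at each step. Define
$$w_k=\lim_{j\to\infty}\tau^{-jN}(u_{k+j})\cdots\tau^{-N}(u_{k+1}),\qquad z_k=w_ku_kx_k .$$
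Then $T^Nz_k=z_{k+1}$, and $|\tau^i(w_k)|\le C\lambda^{N-i}$ for $0\le i\le N$. So the forward orbit of $z_0$ is bounded. If $n$ is large, then for every $k$,
$$S_N\psi(z_k)\ge\sigma\sqrt n-Cm-C\ge1.$$
Any limit of the empirical measures of $z_0$ is a compactly supported invariant probability measure with $\nu(\psi)\ge1/N$. This contradicts 4. ∎

## 7. Proof of Theorem C

**(a)** It suffices to find functions $\varphi_N\ge0$, each at least $1$ somewhere in a fixed compact set, such that
$$\|\varphi_N\|_{L^1}+\|\varphi_N\circ T-\varphi_N\|_\infty\le CN^{-1/2},\qquad \operatorname{Lip}(\varphi_N)\le N^C .$$
Indeed, interpolation then gives $\varphi_N\circ T-\varphi_N\to0$ in $C_b^\theta$ for small $\theta$. For a sparse sequence $N_j$, the function $\varphi=\sum_j j\varphi_{N_j}$ is integrable and has coboundary in $C_b^\theta$. It is not locally essentially bounded.

*Suppose (K) fails.* Then $Y=G/\overline{H\Gamma}$ is a factor of $X$ of positive dimension. It is a quotient of $G/H$, so $T^k$ is $C(1+|k|)^D$-Lipschitz on $Y$. Fix $y_0\in Y$ and put $b(y)=(1-N^2\operatorname{dist}(y,y_0))_+$. Then $\int b=O(N^{-2})$, and the lifts to $X$ of
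$$\varphi_N=\max_{k\in\mathbb Z}\,(1-|k|/N)_+\;b\circ T^k$$
have the required properties.

*Suppose $X$ is compact and (N) fails.* There are $k\ge1$ and a nonzero continuous homomorphism $\chi:G\to\mathbb R$ with $\chi\circ\alpha^k=\chi$. For the lift of $T$ to $G$, the function $\chi\circ T^k-\chi$ is a constant $c_0$.

Let $c_1,\dots,c_p$ be a $\mathbb Z$-basis of $\chi(\Gamma)$, and write $\chi|_\Gamma=\sum c_i\chi_i$. The homomorphisms $\chi_i:\Gamma\to\mathbb Z$ are $\alpha^k$-invariant. A partition of unity gives smooth functions $h_i$ on $G$ with $h_i(g\gamma)=h_i(g)+\chi_i(\gamma)$. Since $X$ is compact, each $h_i$ is Lipschitz and $h_i\circ T^k-h_i$ is bounded.

By Dirichlet's theorem there is $t\in[N,N^{p+2}]$ with $tc_i\in\mathbb Z+e_i$ and $|e_i|\le1/N$ for $0\le i\le p$. Then
$$\Theta=t\chi-\sum_{i\ge1}e_ih_i \pmod 1$$
defines a map $X\to\mathbb R/\mathbb Z$. It has Lipschitz constant $O(N^{p+2})$ and satisfies $\Theta\circ T^k-\Theta=O(1/N)$. It is onto for large $N$, as one sees along a fixed arc on which $\chi$ is nonconstant.

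Choose an arc of $\mathbb R/\mathbb Z$ of length $N^{-1/2}$ and $\Theta_*\mu$-measure $O(N^{-1/2})$. Let $b$ be the tent function of height one on it. Then $\varphi_N=\sum_{0\le j<k}b\circ\Theta\circ T^j$ has the required properties.

**(b)** If the assertion failed, the closed graph theorem would give
$$\|\varphi\|_{C^r}\le C\big(\|\varphi\|_{L^2}+\|\varphi\circ T-\varphi\|_{C^r}\big)$$
for all smooth $\varphi$. The transpose $T^*$ has an invariant plane on which it is conjugate to a rotation. Given $N$, choose an integer vector $k$ with $|k|^r\ge N$ whose direction is sufficiently close to that plane. Then the vectors $k_j=(T^*)^jk$, $0\le j\le N$, have lengths comparable to $|k|$, with constants independent of $N$.

Put $\varphi(x)=\sum_{0\le j<N}\cos(2\pi k_j\cdot x)$. Its coboundary telescopes, so the right side above is $O(|k|^r)$. On the other hand, $\varphi(0)=N$ and all frequencies of $\varphi$ have length comparable to $|k|$. Bernstein's inequality for an annulus gives $\|\varphi\|_{C^r}\ge C^{-1}N|k|^r$. This is a contradiction for large $N$. ∎
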